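\documentclass{amsproc}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\newtheorem{corol}[theor]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}

\newcommand{\M}{\mathcal M}
\newcommand{\X}{\overline{CV}_{PS}(F)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\crs}{cr}

\begin{document}

\title[The Patterson-Sullivan compactification]{The Patterson-Sullivan compactification of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Patterson-Sullivan currents embed the Outer space $CV(F)$ of a free group $F$ in the compact space of projectivized geodesic currents. For a closed surface, Bonahon showed that the same construction produces Thurston's compactification of Teichm\"uller space: a ball whose boundary sphere is the closure of the set of simple closed curves. We prove a counterpart of this theorem for free groups of rank $k\ge 3$.

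The boundary of the Patterson-Sullivan compactification of $CV(F)$ is exactly the closure of the set of primitive conjugacy classes, that is, the minimal set of $Out(F)$ in the space of projectivized currents. The compactification is infinite-dimensional but cell-like. Its boundary has the shape of the Hawaiian earring of dimension $3k-5$. In particular, the reduced \v Cech cohomology of the minimal set is concentrated in degree $3k-5$, where it is free abelian of infinite rank.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $F$ be a free group of finite rank $k\ge 3$. The \emph{Outer space} $CV(F)$ of Culler and Vogtmann~\cite{CV} parametrizes the minimal free discrete actions of $F$ on $\mathbb R$-trees with quotient graph of volume one. It has dimension $3k-4$, and it serves $Out(F)$ as Teichm\"uller space serves the mapping class group. Translation lengths give a compactification $\overline{CV}(F)=CV(F)\cup\partial CV(F)$, modelled on Thurston's.

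Thurston's compactification has a second description, due to Bonahon~\cite{Bo}. Liouville currents embed Teichm\"uller space in the space of projectivized geodesic currents. The closure of the image is a ball, and its boundary is the sphere of projective measured laminations, in which the simple closed curves are dense.

Kapovich and Nagnibeda~\cite{KN1} carried the first step of this construction over to free groups. A \emph{geodesic current} on $F$ is a positive Radon measure on the set of pairs of distinct points of $\partial F$, invariant under $F$ and, in this paper, under the flip. Every $T\in CV(F)$ has a Patterson-Sullivan current $\mu_T$, and they proved that
\[
\tau: CV(F)\to \mathbb PCurr(F),\qquad T\mapsto[\mu_T]
\]
is an $Out(F)$-equivariant topological embedding. We call the closure $\X$ of its image the \emph{Patterson-Sullivan compactification}, and we write $\partial_{PS}CV(F)$ for the complement of the image in $\X$. The same authors later studied the currents $\mu_T$ through their \emph{geometric entropy}~\cite{KN2}.

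Obtaining this compactification was the stated purpose of the embedding theorem in~\cite{KN1}, but what is known about it is mostly negative. Martin~\cite{Ma} introduced the closure $\M\subseteq\mathbb PCurr(F)$ of the set of counting currents of primitive elements, and showed that it is infinite-dimensional. This set is used as the free group version of the space of projective measured laminations, for instance in~\cite{Ham}. Kapovich and Lustig~\cite{KL1} proved that $\M$ is the smallest nonempty closed invariant subset of $\mathbb PCurr(F)$. Hence $\partial_{PS}CV(F)$ contains $\M$ and is not homeomorphic to $\partial CV(F)$. They also showed that there is no continuous equivariant map $\M\to\partial CV(F)$ and, for $k\ge5$, none from $\partial CV(F)$ to $\mathbb PCurr(F)$. To our knowledge, the literature identifies neither the points of $\partial_{PS}CV(F)$ nor the global topology of $\X$ or of $\M$.

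We show that each part of the picture for surfaces nevertheless has an analogue. For a one-edge free splitting $S$ of $F$, let $\ip S\mu$ denote its intersection number with a current $\mu$.

\begin{theor}\label{A} (Theorems~\ref{thm:min} and~\ref{thm:boundary}.)
Let $F$ be free of rank $k\ge 3$. Then
\[
\partial_{PS}CV(F)=\M=\{[\mu]\in\mathbb PCurr(F): \inf_S\ip S\mu=0\}.
\]
In particular, $Out(F)$ acts minimally on $\partial_{PS}CV(F)$.
\end{theor}

A compact subset of an absolute retract is \emph{cell-like} if it can be contracted to a point within each of its neighborhoods. This is an intrinsic property, equivalent to having the shape of a point. We refer to~\cite{MS} for shape theory.

\begin{theor}\label{B} (Theorem~\ref{thm:cell}.)
The compactification $\X$ is cell-like. In particular, it has the \v Cech cohomology of a point.
\end{theor}

One usually proves a statement of this kind by pushing the boundary into the interior with a small homotopy. That is impossible here: maps $\X\to\tau(CV(F))$ arbitrarily close to the identity would force $\dim\X\le 3k-4$. We do not decide whether $\X$ is contractible in the ordinary sense.

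The \emph{$q$-dimensional Hawaiian earring} is the one-point compactification of a disjoint union of countably infinitely many copies of $\mathbb R^q$. It takes the place of Thurston's sphere.

\begin{theor}\label{C} (Theorem~\ref{thm:shape}.)
The space $\partial_{PS}CV(F)=\M$ has the shape of the $(3k-5)$-dimensional Hawaiian earring. Thus its reduced integral \v Cech cohomology vanishes in all degrees except $3k-5$, where it is free abelian of countably infinite rank.
\end{theor}

The two boundaries that Kapovich and Lustig showed to be incompatible therefore cannot be told apart by cohomology.

\begin{corol}\label{D} (Corollary~\ref{cor:two}.)
The \v Cech cohomology groups of $\M$ and of $\partial CV(F)$ are isomorphic as $Out(F)$-modules.
\end{corol}

The proofs are organized around the relation $\ip x\mu<\epsilon$ between a point $x$ of the free splitting complex and a normalized current $\mu$. The currents that satisfy it for some $x$ form a small neighborhood of $\M$ (Section~\ref{sect:min}). An inequality for geometric entropy shows that it holds for the pair $(T,\mu_T)$ once $T$ is outside a compact set (Section~\ref{sect:ps}). For fixed $x$ the relation is convex in $\mu$. For fixed $\mu$ it defines, after a perturbation, a contractible complex (Section~\ref{sect:light}). In the manner of Dowker's theorem on relations~\cite{Do}, this transfers questions about currents to the free splitting complex, where we answer them in Sections~\ref{sect:cell} and~\ref{sect:shape}.

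Several tools are borrowed. Section~\ref{sect:min} uses Whitehead's cut vertex argument~\cite{Wh} and Stallings folds~\cite{St}. The treatment of the thick part in Section~\ref{sect:ps} is close to~\cite{KL4}. Section~\ref{sect:light} combines Hatcher's surgery~\cite{Ha}, in a form related to the dismantling in~\cite{HOP}, with the uncrossing of minimal cuts~\cite{DD,Kr}. The ordering of roses in Section~\ref{sect:shape} follows~\cite{CV}. The link computation there is inspired by those of~\cite{BF,BSV}, which concern a different complex and the $(2k-5)$-connectivity at infinity of the group $Out(F)$.

\section{Currents, cuts and free splittings}\label{sect:prelim}

\begin{conv}
Throughout, $F$ has rank $k\ge3$. A \emph{marked graph} is a finite connected graph $\Gamma$ without degree-one vertices, together with an identification of $\pi_1(\Gamma)$ with $F$. For a reduced path $v$ in $\Gamma$, the \emph{weight} $\ip v\mu$ is the $\mu$-measure of the set of oriented lines in $\widetilde\Gamma$ that contain a given lift of $v$. The weights determine $\mu$, and convergence in $Curr(F)$ is convergence of all weights~\cite{Ka}. A \emph{turn} is a reduced path of two edges, up to inversion.

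A \emph{multicurve} $c$ is a finite collection of cyclically reduced loops. Its counting current $\eta_c$ gives $v$ the number of occurrences of $v^{\pm1}$ in $c$. This defines $\eta_g$ for $1\ne g\in F$.
\end{conv}

Let $cv(F)$ be the unprojectivized Outer space, and let $\overline{cv}(F)$ be the space of trees whose projective classes form the compact space $\overline{CV}(F)$. For $T\in cv(F)$ let $h(T)$ be the volume entropy, and let $\mathcal L(v)$ be the length of a path $v$ in $T/F$. We use the following known facts.

\begin{prop}\label{prop:facts}$ $
\begin{enumerate}
\item \cite{Ka,KL2} There is a continuous $Out(F)$-invariant pairing $\ip T\mu$ on $\overline{cv}(F)\times Curr(F)$, homogeneous in $T$ and linear in $\mu$, with $\ip T{\eta_g}=\|g\|_T$. For $T\in cv(F)$ it equals $\sum_e\mathcal L(e)\ip e\mu$, summed over the unoriented edges of $T/F$.
\item \cite{KL3} If $\mu$ has full support, then $\ip T\mu>0$ for all $T\in\overline{cv}(F)$.
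\item \cite{KN1,KN2} The map $\tau$ is an equivariant topological embedding. For fixed $T$, the weight $\ip v{\mu_T}$ lies between two positive constant multiples of $e^{-h(T)\mathcal L(v)}$. In particular, $\mu_T$ has full support.
\item \cite{Ma,Ka} In any finitely generated free group, the multiples of the currents $\eta_g$ are dense in the space of currents.
\end{enumerate}
\end{prop}

\begin{conv}
Fix a trivalent marked graph $R$ without loop edges, and give its edges length one. We also regard $R$ as a point of $cv(F)$, so that $h(R)=\log2$. We identify $\mathbb PCurr(F)$ with
\[
P=\{\mu\in Curr(F):\ip R\mu=1\},
\]
and we always normalize $\mu_T$ to lie in $P$. The set $P$ is compact and convex in a countable product of lines, hence an absolute retract.
\end{conv}

\begin{defn}[Cuts]
A \emph{cut} is a clopen set $A\subseteq\partial F$ such that $A$ and its complement $A^c$ are nonempty. We call $A$ and $A^c$ its \emph{sides}. The four intersections of a side of $A$ with a side of $B$ are the \emph{corners} of $A$ and $B$. Two cuts \emph{cross} if all their corners are nonempty; otherwise they are \emph{nested}. Put $\ip A\mu=\mu(A\times A^c)$.

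The \emph{shadow} of an oriented edge $e$ of $\widetilde\Gamma$ is the cut formed by the ends of the rays that begin with $e$. Let $\crs(A)$ be the number of unoriented edges of $\widetilde R$ whose shadows cross $A$.
\end{defn}

No element $g\ne1$ preserves a cut, since both sides would contain the attracting fixed point of $g$. Given a cut $A$, call a set \emph{monochromatic} if it lies in one side of $A$.

\begin{lem}\label{lem:cuts}
Let $A,B$ be cuts and let $\Gamma$ be a marked graph.
\begin{enumerate}
\item At some vertex of $\widetilde\Gamma$, all outgoing edges, with at most one exception, have monochromatic shadows, and these shadows do not all lie in the same side of $A$.
\item Only finitely many $g\in F$ are such that $gA$ crosses $B$.
\item Suppose that $A$ and $B$ cross. A cut nested with both is nested with every corner. A cut nested with one of them is nested with $A\cap B$ or with $A\cup B$.
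\end{enumerate}
\end{lem}

\begin{proof}
(1) Root the tree $\widetilde\Gamma$. As $A$ is clopen, only finitely many edges pointing away from the root have non-monochromatic shadows. Take the terminal vertex of a farthest one, or the root if there is none.

(2) Choose finite subtrees $Y_A,Y_B$ such that the edges pointing away from them have monochromatic shadows for $A$, respectively $B$. If $gY_A\cap Y_B=\emptyset$, then an edge between these subtrees has one shadow inside a side of $gA$ and the opposite shadow inside a side of $B$. So a corner is empty.

(3) Let a side $E'$ of a cut $E$ lie in a side $A'$ of $A$. Then $E'$ misses $A\cap B$ or $(A\cup B)^c$, which proves the second claim. Suppose that also a side $E''$ lies in a side $B'$ of $B$. If $E'\ne E''$ then $A'\cup B'=\partial F$, which is impossible. So $E'$ lies in one corner and misses the other three.
\end{proof}

\begin{defn}[Gauge]
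A \emph{gauge} is an $F$-invariant function $f\ge0$ on cuts, with $f(A)=f(A^c)$, such that each set $\{f\le t\}$ consists of finitely many $F$-orbits, and
\[
f(A\cap B)+f(A\cup B)<f(A)+f(B)\quad\text{whenever $A$ and $B$ cross.}\tag{\dag}
\]
\end{defn}

\begin{lem}\label{lem:gauge}
If $\nu\in Curr(F)$ has full support and $\delta>0$, then $f(A)=\ip A\nu+\delta\crs(A)$ is a gauge.
\end{lem}

\begin{proof}
Expanding over corners gives
\[
\ip A\nu+\ip B\nu-\ip{A\cap B}\nu-\ip{A\cup B}\nu=2\nu\big((A\setminus B)\times(B\setminus A)\big)>0 .
\]
By Lemma~\ref{lem:cuts}(3), $\crs$ satisfies the non-strict form of $(\dag)$. Hence $f$ satisfies $(\dag)$.

An edge is counted by $\crs(A)$ exactly when neither of its shadows is monochromatic. Such edges form a finite subtree of $\widetilde R$, and $A$ is a union of shadows of edges leaving that subtree. If there are no such edges, then Lemma~\ref{lem:cuts}(1) shows that $A$ is a union of shadows of edges at one vertex. So a bound on $\crs$ leaves finitely many orbits.
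\end{proof}

\begin{defn}[Free splitting complex]
A \emph{splitting} is a family $S=\{gA,gA^c:g\in F\}$ of pairwise nested cuts. Put $\ip S\mu=\ip A\mu$ and $f(S)=f(A)$. The simplices of the \emph{free splitting complex} $FS$ are the finite sets of splittings all of whose cuts are pairwise nested.
\end{defn}

By the usual correspondence between nested families and trees~\cite{DD}, the simplices of $FS$ are the minimal simplicial $F$-trees with trivial edge stabilizers, the cuts being the shadows of edges. Thus $FS$ is the sphere complex of~\cite{Ha}. The marked graphs with all degrees at least three give the simplices whose interiors make up the open subset $CV(F)\subseteq FS$. An edge $e$ of a marked graph gives a splitting $S$ with $\ip S\mu=\ip e\mu$.

\begin{notation}
For $x\in FS$ with barycentric coordinates $x_S$, put $\ip x\mu=\sum_Sx_S\ip S\mu$. On $CV(F)$ this is the pairing of Proposition~\ref{prop:facts}. For $\epsilon>0$ put
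\begin{gather*}
w(\mu)=\inf_S\ip S\mu,\qquad N_\epsilon=\{\mu\in P:w(\mu)<\epsilon\},\\
O_\epsilon=\{x\in FS:\ip x\mu<\epsilon\text{ for some }\mu\in P\}.
\end{gather*}
The sets $N_\epsilon$ and $O_\epsilon$ are open, and $w(\mu)\le\ip x\mu$ for every $x\in FS$.
\end{notation}

\section{The minimal set}\label{sect:min}

\begin{defn}[Taut current]
The \emph{Whitehead graph} of $\mu$ at a vertex $z$ of a marked graph has the edges starting at $z$ as its vertices. Two of them, $e\ne e'$, are joined if $\ip{e^{-1}e'}\mu>0$. We call $\mu$ \emph{taut} if, in some marked graph, all its Whitehead graphs are connected and have no cut vertex.
\end{defn}

\begin{lem}\label{lem:taut}
The taut currents form an open subset of $P$, on which $w$ is locally bounded away from zero.
\end{lem}

\begin{proof}
Let $\mu$ be taut in $\Gamma$. There is $t>0$ such that every turn of positive $\mu$-weight has $\nu$-weight at least $t$ for all $\nu$ near $\mu$. These $\nu$ are taut. Given a cut $A$, take a vertex as in Lemma~\ref{lem:cuts}(1). The Whitehead graph of $\mu$ there stays connected when the exceptional edge is removed. So it joins an edge with shadow in $A$ to an edge with shadow in $A^c$. Hence $\ip A\nu\ge t$.
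\end{proof}

\begin{defn}[Track]
A \emph{track} is a finite connected graph $\Delta$ without degree-one vertices, marked by a homotopy equivalence $p:\Delta\to R$ that sends edges to edges. A path in $\Delta$ is \emph{legal} if its image is reduced, and a multicurve is legal if all its turns are.
\end{defn}

\begin{lem}\label{lem:unfold}
Suppose that $\mu\in P$ is not taut and that $\ip S\mu>0$ for all $S$. Then there are tracks with arbitrarily many edges in which every turn of positive $\mu$-weight is legal. Moreover, $w(\mu)=0$.
\end{lem}

\begin{proof}
The graph $R$ is such a track. Given one such track $\Delta$, we construct another with one more edge. Every Whitehead graph in $\Delta$ is connected, since otherwise its vertex could be blown up to an edge of weight zero. So at some vertex $z$ the Whitehead graph has a cut vertex $e$. Divide the other edges at $z$ into nonempty sets $E_1,E_2$ that are not joined in the Whitehead graph. Replace $z$ by two vertices $z_1,z_2$, attach $E_i$ at $z_i$, and replace $e$ by an edge from each $z_i$ to the terminal vertex of $e$. (There are no loop edges in $\Delta$, as there are none in $R$.) The new graph folds onto $\Delta$ by a homotopy equivalence, so it is a track. Every line in the support of $\mu$ lifts to it, and the lift is legal.

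In any of these tracks the weights of the edges add up to $\ip R\mu=1$. Hence $w(\mu)=0$.
\end{proof}

Let $\widehat\M\subseteq Curr(F)$ be the closed cone over $\M$.

\begin{lem}\label{lem:elliptic}
If $\ip S\mu=0$ for some splitting $S$, then $\mu\in\widehat\M$.
\end{lem}

\begin{proof}
The current $\mu$ is carried by the complement of an edge in a marked graph. By Proposition~\ref{prop:facts}(4) we may assume that $\mu=a\eta_g+b\eta_h$ with $a,b\ge0$. Here $F=F_1*F_2$, $1\ne g\in F_1$, $1\ne h\in F_2$, and $F_1$ has rank at least two because $k\ge3$. Choose a primitive element $y$ of $F_1$ that does not commute with $g$. Then $u=g^{-n}yg^nh^m$ is primitive in $F$. The cancellation in this product is bounded, so each weight of $\eta_u-2n\eta_g-m\eta_h$ is bounded independently of $n,m\ge1$. Let $t\to\infty$ with $2n/t\to a$ and $m/t\to b$. Then $\eta_u/t\to\mu$.
\end{proof}

\begin{lem}\label{lem:surface}
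Let $\Delta$ be a track with more edges than $R$, and let $c$ be a legal multicurve in $\Delta$. Then some legal multicurve $c^*$ with $\eta_{c^*}\in\widehat\M$ crosses each unoriented edge exactly as often as $c$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:elliptic} we may assume that $c$ crosses every edge. Group the edges starting at a vertex $z$ into \emph{gates} according to their images in $R$. There are two or three gates at $z$. Replace each gate having more than one edge by a binary tree, whose leaves are the edges of the gate and whose root is joined to $z$ by a new edge. This gives a marked graph $\Delta'$ with all degrees two or three. Call the turn between the two children of a new vertex a \emph{cusp}. Legal loops in $\Delta$ correspond exactly to cyclically reduced loops in $\Delta'$ that take no cusp. There is at least one cusp, because a locally injective homotopy equivalence $\Delta\to R$ would be an isomorphism~\cite{St}.

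Thicken $\Delta'$ to an orientable surface $\Sigma$. In the band of each edge draw one strand for each crossing by $c$. In the disc of each vertex draw one arc for each turn of $c$. Since degrees are at most three, these arcs can be drawn disjointly. We obtain a family $c^*$ of disjoint simple closed curves that crosses all edges and turns of $\Delta'$ as often as $c$. Thus $c^*$ gives a legal multicurve in $\Delta$, and its components are essential.

The boundary of $\Sigma$ takes every turn at a trivalent vertex, so some boundary component $\beta$ takes a cusp. Then $\beta$ is not homotopic to a component of $c^*$. The component of $\Sigma\setminus c^*$ containing $\beta$ is therefore neither a disc nor an annulus. It contains an embedded arc from $\beta$ to $\beta$ that cuts off no disc from it. This arc cuts off no disc from $\Sigma$ either, since such a disc could contain no component of $c^*$. The arc is dual to a splitting $S$ with $\ip S{\eta_{c^*}}=0$, and Lemma~\ref{lem:elliptic} applies.
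\end{proof}

\begin{thm}\label{thm:min}
For $\mu\in P$ the following are equivalent:
\begin{enumerate}
\item $\mu\in\M$;
\item $\mu$ is not taut;
\item $w(\mu)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Lemmas~\ref{lem:taut} and~\ref{lem:unfold} show that (2) and (3) are equivalent and define a closed set. Primitive elements satisfy (3), so (1) implies (2) and (3).

Assume (2). By Lemma~\ref{lem:elliptic} we may assume that $\ip S\mu>0$ for all $S$. Take tracks $\Delta_n$ from Lemma~\ref{lem:unfold} whose numbers of edges tend to infinity. The $\mu$-weights of the paths of length $n+1$ in $\Delta_n$ form a circulation on the directed graph whose vertices are the reduced paths of length $n$. Approximate it by a rational circulation with the same support, clear denominators, and decompose the result into cycles. This gives legal multicurves $c_n$ in $\Delta_n$, of total length $\ell_n$, which cross every edge and satisfy $\eta_{c_n}/\ell_n\to\mu$. We will arrange that applying Lemma~\ref{lem:surface} does not change the limit.

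\smallskip
\emph{Step 1: separating the scales.} The vertices of degree at least three divide $\Delta_n$ into at most $3k-3$ arcs. After passing to a subsequence, each arc is either \emph{short}, of bounded length, or \emph{long}, of length tending to infinity. There is at least one long arc, and $c_n$ traverses long arcs $o(\ell_n)$ times.

Fold edges within the union of the short arcs until $p$ is locally injective on it, and call the resulting subgraph $Y_n$. The folds are homotopy equivalences because $p$ is one. The multicurve $c_n$ stays legal and still crosses every edge, so no degree-one vertices appear. We keep the name $\Delta_n$ for the folded track.

The size of $Y_n$ is bounded. Call the components of the union of its cyclically reduced loops the \emph{cores}. We may assume that the cores and their maps to $R$ do not depend on $n$. A reduced path in $Y_n$ crosses each edge outside the cores at most twice. Hence:
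\begin{itemize}
\item[$(*)$] the edges that lie outside the cores and meet a vertex of degree at least three are crossed $o(\ell_n)$ times in total.
\end{itemize}

\smallskip
\emph{Step 2: emptying the cores that are not circles.} Let $C$ be a core of rank at least two. By $(*)$, the multicurve $c_n$ enters $C$ only $o(\ell_n)$ times. So along a subsequence the numbers $\ip v{\eta_{c_n}}/\ell_n$, for reduced paths $v$ in $C$, converge to the weights of a current $\nu_C$ on $\pi_1(C)$. Choose a cyclically reduced loop $g_C$ in $C$ and $\lambda_C\ge0$ with $\lambda_C\eta_{g_C}$ close to $\nu_C$. The immersion $C\to R$ lets us regard both as currents on $F$.

Any two oriented edges of $C$ are the first and last edges of a reduced path in $C$ of bounded length. Also, at each vertex of $C$ there are two edges of $C$ with different images in $R$. Consequently any edge entering $C$ can be joined legally to any edge leaving $C$, or to the loop $g_C$, by a path in $C$ of bounded length.

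Choose an oriented edge $e_n$ outside $C$ that ends in $C$. It is crossed $m_n$ times, where $1\le m_n=o(\ell_n)$. Choose a path $u_n$ in $C$ such that $e_nu_n$ is legal and $u_n$ consists of a bounded initial part followed by $\lfloor\lambda_C\ell_n/m_n\rfloor$ copies of $g_C$. Slide the end of $e_n$ along $u_n$. That is, replace $e_n$ by a new arc with the same endpoints as $e_nu_n$ and the same image in $R$. The result is again a track.

Change $c_n$ as follows. Send each crossing of $e_n$ along the new arc. Delete the components contained in $C$. Replace each remaining visit to $C$ by a path in $C$ of bounded length that makes the multicurve legal. These changes are made at $o(\ell_n)$ places. They remove the part of $c_n$ lying in $C$, and they insert $\lambda_C\ell_n+o(\ell_n)$ copies of $g_C$ and $o(\ell_n)$ further edges. Property $(*)$ persists, and the edges of $C$ are now crossed $o(\ell_n)$ times.

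Do this for each core of rank at least two in turn. We obtain tracks $\Delta'_n$ and legal multicurves $c'_n$ with
\[
\eta_{c'_n}/\ell_n\longrightarrow\mu':=\mu+\sum_C(\lambda_C\eta_{g_C}-\nu_C).
\]

\smallskip
\emph{Step 3: rearranging.} Apply Lemma~\ref{lem:surface} to $c'_n$ to get $c_n^*$. Call an edge of $\Delta'_n$ \emph{exceptional} if it meets a vertex of degree at least three and does not lie in a core that is a circle. Both $c'_n$ and $c^*_n$ cross exceptional edges $o(\ell_n)$ times. A reduced path without exceptional edges stays within one circle core or passes only through vertices of degree two. It is therefore determined by its first edge and its length.

Fix a reduced path $v$ in $R$. Let $E_v$ be the set of oriented edges that begin a path with image $v$ and without exceptional edges. For either multicurve, the number of occurrences of $v^{\pm1}$ in its image differs by $o(\ell_n)$ from the sum, over $e\in E_v$, of the number of crossings of $e^{\pm1}$. This sum is the same for $c'_n$ and $c^*_n$. Hence $\eta_{c_n^*}/\ell_n\to\mu'$, and $\mu'\in\widehat\M$. Since $\mu'$ can be taken arbitrarily close to $\mu$, we get $\mu\in\M$.
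\end{proof}

\begin{cor}\label{cor:basis}
The sets $N_\epsilon$ form a neighborhood basis of $\M$ in $P$.
\end{cor}

\begin{proof}
They are open and contain $\M$. The complement of an open neighborhood of $\M$ is a compact set of taut currents. By Lemma~\ref{lem:taut}, $w$ has a positive lower bound on it.
\end{proof}

\section{Geometric entropy and the Patterson-Sullivan boundary}\label{sect:ps}

The \emph{geometric entropy}~\cite{KN2} of $\mu\ne0$ with respect to $T\in cv(F)$ is
\[
h_T(\mu)=\liminf_{\mathcal L(v)\to\infty}\frac{-\log\ip v\mu}{\mathcal L(v)},
\]
where $v$ ranges over the reduced paths in $T/F$. By Proposition~\ref{prop:facts}(3), $h_T(\mu_T)=h(T)$. For $T'=T$ the next statement is the bound $h_T(\mu)\le h(T)$ of~\cite{KN2}.

\begin{prop}\label{prop:entropy}
For all $T,T'\in cv(F)$ and all nonzero $\mu\in Curr(F)$,
\[
h_T(\mu)\ip T\mu\le h(T')\ip{T'}\mu .
\]
\end{prop}

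\begin{proof}
We may assume that $h_T(\mu)>0$. Let $0<s<h_T(\mu)$ and $s'>h(T')$. Scale $\mu$ so that the weights of the oriented edges of $T/F$ add up to one. Then the numbers $p_v=\ip v\mu$, for reduced paths $v$ with $n$ edges, form a probability vector. Extend each $v$ by boundedly many edges to a cyclically reduced loop $g_v$. The expected number of occurrences in $v$ of a fixed path $u$ with $m$ edges is $(n-m+1)\ip u\mu$. Therefore
\[
\nu_n:=\frac1n\sum_vp_v\eta_{g_v}\longrightarrow2\mu .
\]
By the choice of $s$ we have $-\log p_v\ge s\|g_v\|_T-O(1)$. Concavity of the logarithm gives
\[
-\sum_vp_v\log p_v\le s'\sum_vp_v\|g_v\|_{T'}+\log\sum_ve^{-s'\|g_v\|_{T'}} .
\]
Each conjugacy class arises from $O(n)$ paths $v$, and the sum of $e^{-s'\|g\|_{T'}}$ over all conjugacy classes converges. So the last term is at most $\log n+O(1)$. It follows that $s\ip T{\nu_n}\le s'\ip{T'}{\nu_n}+o(1)$. Let $n\to\infty$, and then let $s\to h_T(\mu)$ and $s'\to h(T')$.
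\end{proof}

\begin{prop}\label{prop:proper}
For every $\epsilon>0$ the set
\[
K_\epsilon=\{T\in CV(F):\ip T{\mu_T}\ge\epsilon\}
\]
is compact.
\end{prop}

\begin{proof}
The set is closed. For $T\in K_\epsilon$, Proposition~\ref{prop:entropy} with $T'=R$ gives $h(T)\le(\log2)/\epsilon$. Let $\delta$ be the length of a shortest embedded loop in $T/F$. This loop and another based loop of length at most $2$ generate a free group of rank two. Restricting the Poincar\'e series to positive words in these two elements gives $e^{-\delta h(T)}+e^{-2h(T)}\le1$. So $\delta$ is bounded away from zero on $K_\epsilon$, and $K_\epsilon$ lies in the $Out(F)$-orbit of a compact set.

Suppose that a sequence $T_n\in K_\epsilon$ leaves every compact set. Passing to a subsequence, write $T_n=\phi_nT'_n$, where $T'_n\to T'\in CV(F)$ and the $\phi_n\in Out(F)$ are distinct. We may also assume that $t_n^{-1}\phi_n^{-1}R\to Y\in\overline{cv}(F)$ for some $t_n>0$. Only finitely many outer automorphisms keep the translation lengths of all words of length at most two in a fixed basis below a given bound. Hence $t_n\to\infty$. By Proposition~\ref{prop:facts},
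\[
\frac1{t_n}\cdot\frac{\ip R{\mu_{T_n}}}{\ip{T_n}{\mu_{T_n}}}
=\frac{\ip{t_n^{-1}\phi_n^{-1}R}{\mu_{T'_n}}}{\ip{T'_n}{\mu_{T'_n}}}
\longrightarrow\frac{\ip Y{\mu_{T'}}}{\ip{T'}{\mu_{T'}}}>0 .
\]
But the left side is at most $1/(t_n\epsilon)$, a contradiction.
\end{proof}

\begin{thm}\label{thm:boundary}
We have $\partial_{PS}CV(F)=\M$.
\end{thm}

\begin{proof}
A point of $\partial_{PS}CV(F)$ is the limit of a sequence $\mu_{T_n}$ where $T_n$ leaves every compact set. By Proposition~\ref{prop:proper}, $w(\mu_{T_n})\le\ip{T_n}{\mu_{T_n}}\to0$. By Corollary~\ref{cor:basis} the limit lies in $\M$.

Conversely, let $a$ be primitive. Take a marked rose with a petal $a$, and let $T_n\in CV(F)$ give this petal length $1/n$ and the other petals equal lengths. Since $\ip{T_n}{\mu_{T_n}}\to0$, the $\mu_{T_n}$-weights of the other petals tend to zero. So $[\mu_{T_n}]\to[\eta_a]$. Hence $\M\subseteq\X$. Finally, each $\mu_T$ has full support, so it is taut and does not belong to $\M$.
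\end{proof}

\begin{cor}\label{cor:exhaust}
Each set $FS\setminus O_\epsilon$ is a compact subset of $K_\epsilon$. Every compact subset of $CV(F)$ misses $O_\epsilon$ for some $\epsilon>0$.
\end{cor}

\begin{proof}
If $x\in FS\setminus CV(F)$, then $\ip x{\eta_g}=0$ for some $g\ne1$, so $x\in O_\epsilon$. Thus the closed set $FS\setminus O_\epsilon$ lies in $K_\epsilon$. The second claim holds because the pairing is positive and continuous on $CV(F)\times P$.
\end{proof}

\section{Splittings of small weight}\label{sect:light}

\begin{thm}\label{thm:sublevel}
Let $f$ be a gauge and let $0<\epsilon\le\infty$. The full subcomplex $\mathcal K$ of $FS$ spanned by the splittings with $f(S)<\epsilon$ is empty or contractible.
\end{thm}

The case $\epsilon=\infty$ is Hatcher's theorem that $FS$ is contractible~\cite{Ha}.

\begin{proof}
Assume that $\mathcal K\ne\emptyset$, and let $B$ minimize $f$ among all cuts. By $(\dag)$, no translate of $B$ crosses $B$. So $B$ defines a splitting $S_B$, which is a vertex of $\mathcal K$. For a splitting $S$, let $i(S)$ be the number of $g\in F$ such that $gB$ crosses a given cut of $S$. This number is finite and does not depend on the cut.

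We show that every finite subcomplex $Z\subseteq\mathcal K$ is null-homotopic in $\mathcal K$, by induction on the sum of $i(S)$ over the vertices of $Z$. If the sum is zero, then $Z$ lies in the star of $S_B$. Otherwise let $\mathcal E$ be the set of all cuts of vertices of $Z$. Among the finitely many members of $\mathcal E$ that cross $B$, choose one, $A$, that is minimal under inclusion. Let $S_A$ be its splitting, and put $D=A\cap B$. Since $f(A\cup B)\ge f(B)$, inequality $(\dag)$ gives $f(D)<f(A)$.

If $E\in\mathcal E$ and $E\subsetneq A$, then $E$ does not cross $B$, while $E^c\supseteq A^c$ meets both sides of $B$. Thus
\[
E\in\mathcal E,\ E\subsetneq A\quad\Longrightarrow\quad E\subseteq B\ \text{ or }\ E\subseteq B^c.\tag{\ddag}
\]
It follows that every $E\in\mathcal E$ nested with $A$ is nested with $D$. Indeed, some side of $E$ lies in $A^c$, or equals $A$, or is properly contained in $A$. In the last case it lies in $D$ or misses $D$, by $(\ddag)$.

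Next we check that $D$ is nested with $gD$ for $g\ne1$. This is clear if $A\cap gA=\emptyset$. If $gA\subsetneq A$, then $gA$, and hence $gD$, lies in $D$ or misses $D$. The case $A\subsetneq gA$ is symmetric. In the remaining case $A^c\subsetneq gA$. Applying $(\ddag)$ to $gA^c$ and to $g^{-1}A^c$ shows that the indicator function $1_B$ is constant on $gA^c$ and that $1_{gB}$ is constant on $A^c$. We claim that every value of the pair $(1_D,1_{gD})$ is a value of the pair $(1_B,1_{gB})$. On $A\cap gA$ the two pairs agree. On $A^c$ the first pair is constant, and it agrees with the second on the nonempty set $A^c\cap B^c$. The set $gA^c$ is treated in the same way. Since $B$ and $gB$ are nested, so are $D$ and $gD$.

Thus $D$ defines a vertex $S_D$ of $\mathcal K$, and adding $S_D$ to any simplex of $Z$ that contains $S_A$ gives a simplex of $\mathcal K$. The simplicial map $Z\to\mathcal K$ that sends $S_A$ to $S_D$ and fixes the other vertices is therefore homotopic to the inclusion. By Lemma~\ref{lem:cuts}(3), a translate of $B$ nested with $A$ is nested with $D$. Also, $B$ crosses $A$ but not $D$. Hence $i(S_D)<i(S_A)$, and the induction hypothesis applies to the image of $Z$.
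\end{proof}

\begin{defn}[Light map]
Let $Q$ be a compact metrizable space and let $q\mapsto\mu_q$ be a continuous map $Q\to N_\epsilon$. A continuous map $x$ from a subset of $Q$ to $FS$ is \emph{$\epsilon$-light} if $\ip{x(q)}{\mu_q}<\epsilon$ for all $q$ in its domain.
\end{defn}

It is important for Theorem~\ref{B} that $Q$ may be infinite-dimensional in the next statement.

\begin{prop}\label{prop:extend}
Every $\epsilon$-light map $x$ on a closed, possibly empty, subset $Q_0\subseteq Q$ extends to an $\epsilon$-light map on $Q$.
\end{prop}

\begin{proof}
The image of $x$ lies in a finite subcomplex, which is an absolute neighborhood retract. So $x$ extends to an $\epsilon$-light map on a closed neighborhood $Q_1$ of $Q_0$. Fix a current $\nu$ of full support and put
\[
f_q(A)=\ip A{\mu_q+\delta\nu}+\delta\crs(A).
\]
By compactness we can choose $\delta>0$ so that for every $q\in Q$ some splitting has $f_q(S)<\epsilon$, and so that $\sum_Sx(q)_Sf_q(S)<\epsilon$ for $q\in Q_1$. Let $\mathcal K_q$ be the full subcomplex spanned by the splittings with $f_q(S)<\epsilon$. It is contractible by Lemma~\ref{lem:gauge} and Theorem~\ref{thm:sublevel}. Its vertices belong to the finite set $\{S:\crs(S)<\epsilon/\delta\}$. So the $\mathcal K_q$ are finite complexes, and only finitely many different ones occur.

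For $q\in Q_1$ let $y(q)\in\mathcal K_q$ be the point whose barycentric coordinates are proportional to
\[
x(q)_S\cdot\max\{0,\epsilon-f_q(S)\}.
\]
These numbers are not all zero, and $y$ is continuous. We extend $y$ to $Q$, keeping $y(q)\in\mathcal K_q$. List the different complexes $\mathcal K_q$ as $\mathcal K^1,\dots,\mathcal K^r$ in order of nondecreasing size. The sets
\[
Q^j=\{q:\mathcal K_q\subseteq\mathcal K^j\}=\{q:f_q(S)\ge\epsilon\text{ for all }S\notin\mathcal K^j\}
\]
are closed and cover $Q$. Suppose that $y$ is defined on $Q_1\cup Q^1\cup\dots\cup Q^{j-1}$. It maps the intersection of this set with $Q^j$ into $\mathcal K^j$. A finite contractible complex is an absolute retract, so $y$ extends over $Q^j$ with values in $\mathcal K^j$. At each new point $q$ we have $\mathcal K_q=\mathcal K^j$, so the condition is kept.

The map $y$ is $\epsilon$-light. For $q\in Q_1$ the points $x(q)$ and $y(q)$ lie in a common simplex. Choose a continuous $\chi:Q\to[0,1]$ equal to one on $Q_0$ and supported in the interior of $Q_1$. Then $\chi x+(1-\chi)y$ is the required extension.
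\end{proof}

\begin{cor}\label{cor:dowker}
There is a continuous map $\gamma_\epsilon:O_\epsilon\to N_\epsilon$ with $\ip x{\gamma_\epsilon(x)}<\epsilon$ for all $x$. It is a homotopy equivalence. As $\epsilon$ varies, these maps commute with the inclusions up to homotopy.
\end{cor}

\begin{proof}
The open sets $\{x:\ip x\mu<\epsilon\}$, for $\mu\in P$, cover $O_\epsilon$. Averaging the currents $\mu$ by a subordinate partition of unity gives $\gamma_\epsilon$. For $\epsilon'<\epsilon$, the straight-line homotopy from $\gamma_{\epsilon'}$ to the restriction of $\gamma_\epsilon$ stays in $N_\epsilon$.

Let $Q$ be a closed ball. Suppose that $\alpha:\partial Q\to O_\epsilon$ and $\beta:Q\to N_\epsilon$ satisfy $\beta|_{\partial Q}=\gamma_\epsilon\alpha$. Then $\alpha$ is $\epsilon$-light for the family $\beta$. It extends to an $\epsilon$-light map $\bar\alpha$ on $Q$, which takes values in $O_\epsilon$. The straight-line homotopy from $\beta$ to $\gamma_\epsilon\bar\alpha$ stays in $N_\epsilon$ and is constant on $\partial Q$. So $\gamma_\epsilon$ is a weak homotopy equivalence. Both spaces have the homotopy type of CW complexes, being open in a simplicial complex and in an absolute retract.
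\end{proof}

\section{The compactification is cell-like}\label{sect:cell}

\begin{thm}\label{thm:cell}
The inclusion of $\X$ in any neighborhood $U\subseteq P$ is null-homotopic.
\end{thm}

\begin{proof}
We factor the inclusion, up to homotopy, through the contractible complex $FS$. By Corollary~\ref{cor:basis}, choose $\epsilon$ with $N_\epsilon\subseteq U$. By Proposition~\ref{prop:proper} and Corollary~\ref{cor:exhaust}, choose $0<\delta<\epsilon/2$ with $O_{2\delta}\cap K_\epsilon=\emptyset$.

By Theorem~\ref{thm:boundary}, $\X$ is the union of the compact sets $\tau(K_\delta)$ and
\[
Q=\M\cup\{\mu_T: T\in CV(F),\ \ip T{\mu_T}\le\delta\}\subseteq N_{2\delta}.
\]
On $Q\cap\tau(K_\delta)$ the map $\tau^{-1}$ is $2\delta$-light for the inclusion $Q\to N_{2\delta}$. Proposition~\ref{prop:extend} therefore gives a continuous map $\sigma:\X\to FS$ that equals $\tau^{-1}$ on $\tau(K_\delta)$ and is $2\delta$-light on $Q$.

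Choose a continuous $\chi:FS\to[0,1]$ equal to one on $K_\delta$, with compact support in $CV(F)$. The set $K_\delta$ is a neighborhood of $K_\epsilon\supseteq FS\setminus O_\epsilon$. So the formula
\[
G(x)=\chi(x)\mu_x+(1-\chi(x))\gamma_\epsilon(x),
\]
with terms of coefficient zero omitted, defines a continuous map $G:FS\to P$. For $x\in K_\delta$ we have $G(x)=\mu_x\in U$. For $x\notin K_\epsilon$ we have $\ip x{G(x)}<\epsilon$, and so $G(x)\in N_\epsilon$. Thus $G$ maps $FS$ into $U$.

If $\mu\in\tau(K_\delta)$, then $G\sigma(\mu)=\mu$. If $\mu\in Q$, then $x=\sigma(\mu)$ lies in $O_{2\delta}$, hence outside $K_\epsilon$. Both $\ip x\mu$ and $\ip x{G(x)}$ are then less than $\epsilon$, so the segment from $\mu$ to $G\sigma(\mu)$ lies in $N_\epsilon$. The inclusion is therefore homotopic in $U$ to $G\sigma$, which is null-homotopic in $U$.
\end{proof}

\begin{cor}\label{cor:two}
For every $j$, the reduced \v Cech cohomology groups of $\M$ and of $\partial CV(F)$ in degree $j$ are both $Out(F)$-equivariantly isomorphic to $H_c^{j+1}(CV(F))$.
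\end{cor}

\begin{proof}
The space $\X$ is \v Cech acyclic by Theorem~\ref{thm:cell}, and $\overline{CV}(F)$ is contractible (see~\cite{GL}). For each of them, apply the exact sequence of the pair formed by the compactification and its boundary.
\end{proof}

\section{The shape of the boundary}\label{sect:shape}

The shape of a compact subset of an absolute retract is represented by the inverse system of its open neighborhoods, taken in the pro-homotopy category~\cite{MS}. By Corollaries~\ref{cor:basis} and~\ref{cor:dowker}, the shape of $\M$ is represented by the system $(O_\epsilon)$. We first replace it by a sequence of subcomplexes.

\begin{conv}
Fix a gauge $f=\ip\cdot\nu+\crs$ that takes distinct values on distinct splittings. It exists by Baire's theorem. Indeed, distinct splittings have distinct length functions, so each equation $f(S)=f(S')$ defines a closed nowhere dense set of currents $\nu$, while the currents of full support form a dense $G_\delta$.

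A \emph{rose} is a simplex of $FS$ given by a marked graph with one vertex. Its \emph{norm} is the sum of $f$ over its $k$ petals. Only finitely many roses have norm below a given bound, so we can list them as $\rho_1,\rho_2,\dots$ in order of nondecreasing norm. Let $L_n$ be the subcomplex formed by the simplices that have none of $\rho_1,\dots,\rho_n$ as a face. Thus $L_0=FS$.
\end{conv}

\begin{lem}\label{lem:Ln}
The inverse sequence $L_0\supseteq L_1\supseteq\cdots$ represents the shape of $\M$.
\end{lem}

\begin{proof}
The open set $FS\setminus L_n$ is a union of finitely many open simplices of $CV(F)$, and these sets exhaust $CV(F)$. Let $t_n:FS\to[0,1]$ be linear on the simplices of the barycentric subdivision, zero on $L_n$, and one at all other barycenters. For $0<\delta<1$ the set $\{t_n<\delta\}$ deformation retracts onto $L_n$, and its complement is a compact subset of $CV(F)$. Every compact subset of $CV(F)$ lies in such a complement. By Corollary~\ref{cor:exhaust}, the sets $\{t_n<\delta\}$ and the sets $O_\epsilon$ are mutually cofinal.
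\end{proof}

Fix a rose $\rho$. Let $H$ be the set of its $2k$ oriented petals, identified with the edges starting at one vertex of its universal cover. A nonempty proper subset $\alpha\subset H$ determines a cut, the union of the shadows of its members, and so a number $f(\alpha)$. We write $f(e)$ for $f(\{e\})$. The vertices of the link of $\rho$ in $FS$ are the bipartitions $\{\alpha,H\setminus\alpha\}$ with at least two elements on each side. They span a simplex when they are pairwise nested.

\begin{defn}[Admissible set]
We call $\alpha$, and its bipartition, \emph{admissible} if $f(\alpha)\ge f(e)$ for every $e\in H$ that $\alpha$ separates from $e^{-1}$. Singletons are admissible.

Let $\mathcal D$ be a partition of $H$ into $m\ge3$ admissible sets. Let $Z(\mathcal D)$ be the full subcomplex of the link of $\rho$ spanned by the admissible bipartitions in which each side is a union of at least two members of $\mathcal D$.
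\end{defn}

We regard the empty complex as having reduced homology $\mathbb Z$ in degree $-1$.

\begin{prop}\label{prop:link}
The reduced homology of $Z(\mathcal D)$ is free abelian and concentrated in degree $m-4$.
\end{prop}

\begin{proof}
The dimension of $Z(\mathcal D)$ is at most $m-4$, so only concentration needs proof. We grade augmented chain complexes by the number of vertices of a simplex, called its \emph{size}. The claim is that the homology is concentrated in size $m-3$. We use induction on $m$. For $m=3$ the complex is empty and the claim holds.

Among the petals $e$ with $e$ and $e^{-1}$ in different members of $\mathcal D$, choose one with $c=f(e)$ largest. Number the members $D_1,\dots,D_m$ so that $e\in D_1$ and $e^{-1}\in D_2$. If there is no such petal, put $c=0$ and number them arbitrarily. Let $J=\{3,\dots,m\}$. For $I\subseteq J$ put $D_I=\bigcup_{i\in I}D_i$ and $\varphi(I)=f(D_1\cup D_I)$. By the choice of $e$,
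\[
D_1\cup D_I\text{ is admissible}\iff\varphi(I)\ge c .
\]
In particular, $\varphi(\emptyset)\ge c$ and $\varphi(J)\ge c$. If neither of $I,I'$ contains the other, the corresponding cuts cross. So by $(\dag)$ we have $\varphi(I\cap I')+\varphi(I\cup I')\le\varphi(I)+\varphi(I')$ for all $I,I'\subseteq J$.

The complex $Z(\mathcal D)$ has two kinds of vertices. An \emph{axial} vertex has a side $D_1\cup D_I$ with $\emptyset\ne I\subsetneq J$. A \emph{lateral} vertex has a side $D_Y$ with $Y\subseteq J$ and $|Y|\ge2$. Two axial vertices are adjacent when one set $I$ contains the other. Two lateral vertices are adjacent when the sets $Y$ are disjoint or one contains the other. An axial vertex $I$ and a lateral vertex $Y$ are adjacent when $Y\subseteq I$ or $Y\cap I=\emptyset$.

To a simplex associate the partition $\pi$ of $J$ whose blocks are its maximal lateral sets and the remaining singletons. Deleting a maximal lateral vertex increases the number of blocks, and deleting any other vertex preserves $\pi$. Filter the augmented chain complex by the number of blocks. The associated graded complex is a direct sum over the partitions $\pi$ for which $D_Y$ is admissible for each block $Y$. The summand of $\pi$ is
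\[
\widetilde C(\Pi^+)\otimes\bigotimes_{Y\in\pi,\ |Y|\ge2}\big(\mathbb Z[Y]\otimes\widetilde C(Z(\mathcal D_Y))\big).
\]
Here $[Y]$ is a generator of size one, and $\mathcal D_Y$ consists of $H\setminus D_Y$ and the $D_i$ with $i\in Y$. Also, $\Pi$ is the order complex of the poset of nonempty proper unions of blocks of $\pi$, and $\Pi^+$ is its full subcomplex on the sets with $\varphi(I)\ge c$. By induction, the factor of a block $Y$ has free homology concentrated in size $|Y|-1$.

Let $\pi$ have $r$ blocks, so that $\Pi$ is an $(r-2)$-sphere. Let $\Pi^-$ be its full subcomplex on the sets with $\varphi(I)<c$. Suppose that $\Pi^-\ne\emptyset$. Let $I_0$ minimize $\varphi$ over all unions of blocks, including $\emptyset$ and $J$. Then $I_0\in\Pi^-$, and for every vertex $I$ of $\Pi^-$ we have
\[
\varphi(I\cup I_0)\le\varphi(I)+\varphi(I_0)-\varphi(I\cap I_0)\le\varphi(I)<c .
\]
So $I\cup I_0\in\Pi^-$, and the inclusions $I\subseteq I\cup I_0\supseteq I_0$ contract $\Pi^-$. By Alexander duality, $\Pi^+$ is acyclic. If instead $\Pi^-=\emptyset$, then $\Pi^+=\Pi$ has homology $\mathbb Z$ in size $r-1$.

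In both cases the K\"unneth formula shows that the summand of $\pi$ has homology only in size
\[
(r-1)+\sum_{Y\in\pi}(|Y|-1)=|J|-1=m-3 .
\]
The filtration is finite, so the same holds for $Z(\mathcal D)$.
\end{proof}

\begin{prop}\label{prop:wedge}
Put $q=3k-5$. Each $L_n$ is homotopy equivalent to a wedge of finitely many, say $b_n$, spheres of dimension $q$. The maps $H_q(L_n)\to H_q(L_{n-1})$ are surjective, and $b_n\to\infty$.
\end{prop}

\begin{proof}
The roses that are faces of a marked graph $\Gamma$ are the complements of its maximal trees. Since $f$ takes distinct values on the edges of $\Gamma$, exactly one of these roses has least norm. By the exchange criterion for spanning trees, it is the one for which $f(\alpha)>f(e)$ whenever a tree edge $\alpha$ lies on the cycle closed up by a petal $e$. An edge $\alpha$ lies on that cycle exactly when its bipartition separates $e$ from $e^{-1}$. So $\rho_n$ is the first rose of $\Gamma$ in our list if and only if $\Gamma$ is obtained from $\rho_n$ by adding admissible bipartitions.

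Let $Z_n$ be the complex $Z(\mathcal D)$ for the rose $\rho_n$ and the partition into $2k$ singletons. We have shown that
\[
L_{n-1}=L_n\cup(\rho_n*Z_n),\qquad L_n\cap(\rho_n*Z_n)=\partial\rho_n*Z_n .
\]
The join $\rho_n*Z_n$ is contractible, and $\partial\rho_n*Z_n$ is the $(k-1)$-fold suspension of $Z_n$. By Proposition~\ref{prop:link}, $Z_n$ is nonempty. So $\partial\rho_n*Z_n$ is simply connected, and its reduced homology is free and concentrated in degree $(k-1)+(2k-4)=q$. Start from the contractible complex $L_0$ and apply the theorems of van Kampen and Mayer--Vietoris inductively. They show that $L_n$ is simply connected, that its reduced homology is concentrated in degree $q$, and that
\[
0\to H_q(\partial\rho_n*Z_n)\to H_q(L_n)\to H_q(L_{n-1})\to0
\]
is exact. This proves everything except that the nondecreasing sequence $b_n$ is unbounded.

Suppose that it is bounded. The locally finite $(q+1)$-cycles of $CV(F)$ with coefficients in $\mathbb Z/2$ form the inverse limit of the groups $H_{q+1}(FS,L_n;\mathbb Z/2)\cong(\mathbb Z/2)^{b_n}$. So there are only finitely many such cycles.

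For a finite collection $\beta$ of nontrivial conjugacy classes, let $\mathcal Z_\beta$ be the set of trivalent marked graphs in which $\beta$ takes every turn exactly once. Collapse a non-loop edge in such a graph. At the resulting vertex of degree four, the turns of $\beta$ form a $4$-cycle. Hence exactly two of the three trivalent resolutions of that vertex belong to $\mathcal Z_\beta$. Thus $\mathcal Z_\beta$ is a locally finite cycle modulo two. Every trivalent marked graph lies in some $\mathcal Z_\beta$: take $\beta$ to be the boundary of a thickening.

So finitely many sets $\mathcal Z_{\beta_1},\dots,\mathcal Z_{\beta_r}$ contain all trivalent marked graphs. For every $\phi\in Out(F)$ and every $j$, some $\beta_i$ then has length $6k-6$ in $\phi^jR$. As $k\ge3$, we can take $\phi$ without periodic nontrivial conjugacy classes. Then the length of each $\beta_i$ in $\phi^jR$ tends to infinity, a contradiction.
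\end{proof}

\begin{thm}\label{thm:shape}
The space $\M$ has the shape of the $(3k-5)$-dimensional Hawaiian earring.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:wedge} we can inductively choose bases of the groups $H_q(L_n)$ in which the bonding maps are coordinate projections. Since $q\ge2$, these bases are realized by homotopy equivalences with wedges of $q$-spheres. Maps between such wedges are determined up to homotopy by their effect on homology. So, in the homotopy category, $(L_n)$ is a sequence of wedges of $b_n\to\infty$ spheres in which each bonding map collapses the new spheres. The inverse limit of this sequence of wedges is the $q$-dimensional Hawaiian earring. Lemma~\ref{lem:Ln} completes the proof.
\end{proof}

The \v Cech cohomology of $\M$ is the direct limit of the groups $H^*(L_n)$. Theorem~\ref{C} from the Introduction now follows from Theorems~\ref{thm:boundary} and~\ref{thm:shape}.

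\end{document}
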